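\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Ric}}

\begin{document}

\title{Expanding Vacuum Spacetimes on All Aspherical Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed, orientable, aspherical three-manifold is the Cauchy surface of a future complete vacuum spacetime whose constant mean curvature slices realize its geometric decomposition.
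After rescaling, the curvature is bounded, the hyperbolic pieces converge, the Seifert pieces collapse to their bases, and the volume tends to its topological infimum.
There is no condition on the gluing maps, so graph manifolds and mixed manifolds are included.
The pieces are joined by \(T^2\)-symmetric necks.
A neck which meets a Seifert piece is not self-similar, and its area grows like \(\exp(c(\log t)^{1/3})\).
\end{abstract}

\maketitle

\section{Introduction}

Fischer and Moncrief \cite{FM} and Anderson \cite{An} proposed that an expanding vacuum spacetime should, at late times, display the geometric decomposition of its closed Cauchy surface \(M\).
Let \(g_t\) be the metric on the slice of constant mean curvature \(3/t\).
In their picture \(t^{-2}g_t\) converges on the hyperbolic pieces of \(M\) and collapses elsewhere.
The reduced volume \(t^{-3}\vol(M,g_t)\), which never increases, should tend to its infimum over all initial data.
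That infimum is the total volume of the hyperbolic pieces (see \cite{MM,Re}).
Weak forms of this picture have been proved under a priori curvature bounds \cite{An,Re,Lo}, but those theorems assume that the spacetime exists.

The solutions whose future is understood live on manifolds with a single geometric piece.
They include the locally homogeneous solutions \cite{FM}, perturbations of hyperbolic cones \cite{AM}, and small \(U(1)\)-symmetric solutions \cite{CM}.
They also include the \(T^2\)-symmetric solutions on \(T^3\) studied by Ringstr\"om \cite{Ri04,Ri15}, LeFloch and Smulevici \cite{LS}, and Berger, Isenberg and Layne \cite{BIL}, whose stated motivation is the picture above.
It is natural to ask whether that picture can occur when \(M\) has several pieces, and for which \(M\).

Anderson \cite{An} asked for a solution in which two cusped hyperbolic manifolds separate along a torus neck.
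Reiris \cite{Re} found a self-similar Gowdy metric with the right ends, the \emph{double cusp}, and used it to build initial data.
Bellati and Reiris \cite{BR} proved that this neck, taken alone, is stable under \(T^2\)-symmetric perturbations.
Yasuno, Koike and Siino \cite{YKS} studied the gluing of homogeneous pieces across thin shells.
We know of no published vacuum solution whose future has been determined on a non-geometric aspherical manifold, and of no model for a neck adjacent to a Seifert piece.

Our main result, Theorem \ref{main}, states roughly that \emph{every closed, orientable, aspherical three-manifold which is not geometric carries a future complete vacuum spacetime that behaves as Fischer, Moncrief and Anderson predicted.}
The geometric aspherical manifolds carry locally homogeneous solutions with this behavior \cite{FM,An}.
So among aspherical manifolds there is no topological obstruction, either to future completeness or to dynamical geometrization.

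Let us describe the proof.
On each piece we start from a cone which is flat, or nearly so, and we join the cusps by Gowdy metrics.
There are two main difficulties.

First, in a Seifert cusp the conformal class of the torus degenerates, and the double cusp does not fit.
Section \ref{prelim} gives an explicit family of necks which fits every pair of cusps.
The Euler numbers of the Seifert pieces turn out to be lower order errors, which is why the gluing maps are unrestricted.

Second, each neck radiates into the adjacent pieces, which reflect the radiation back through the necks.
The successive echoes have decay rates which accumulate at the rate of free waves, so no expansion in powers of \(t\) gets past that rate.
We sum all the echoes at once by a fixed point argument (Proposition \ref{first}).
Errors which decay faster than free waves are then removed by solving backward in time.
This gives a metric whose Ricci tensor decays faster than any power of \(t\), and a final correction makes it Ricci flat.

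Several tools are borrowed.
The linear theory on the pieces adapts the decompositions of \cite{AM,CM} and the treatment of cusps by Lax and Phillips \cite{LP}.
The use of a smoothing operator against loss of derivatives goes back to Nash and Moser.
Correcting an approximate solution backward from infinity is a familiar method; see for example \cite{DHR}.

Our solutions are built from infinity, and we do not claim that they are stable.
We also make no claim about manifolds which are not aspherical.

\section{Preliminary Computations}\label{prelim}

Let \(M\) be closed, connected, orientable, aspherical and not geometric.
By the geometrization theorem (see \cite[Ch.~1]{AFW}), \(M\) can be cut along a nonempty finite family of disjoint incompressible tori and Klein bottles into pieces \(X\) of two kinds.
Either \(X=B\) is a hyperbolic manifold of finite volume and dimension \(n=3\), or \(X\) is Seifert fibred over a hyperbolic orbifold \(B\) of finite area and dimension \(n=2\).
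We regard a Klein bottle as a torus between two copies of the adjacent cusp, modulo an involution.
We take the family minimal, so fibres on opposite sides of a torus are never parallel.

Put \(\nu=(n-1)/2\).
Fix a complete hyperbolic metric \(g_B\) on each \(B\), and a length for the regular fibre of each Seifert piece.
With \(T=e^\tau\), the model metric on a piece is
\[
g_0=-dT^2+T^2g_B\quad(n=3),\qquad g_0=-dT^2+T^2g_B+\vartheta^2\quad(n=2).
\]
Here \(\vartheta\) is a connection form which restricts to arclength on the fibres and has constant coefficients in the cusps.

In a cusp, \(g_B=dr^2+e^{-2r}|dz|^2\) for \(r\ge-1\), and we set \(r=-1\) on the rest of \(B\).
We choose the origins of \(r\) so that all cusp tori have the same area at \(T=1\), \(r=0\), and we glue them by affine maps.
With \(u=Te^{-r}\) and \(v=Te^r\),
\[
g_0=-du\,dv+u^{2\nu}\cH_0(u).
\]
The flat metric \(\cH_0\) has fixed area, so it is a point of the hyperbolic plane \(\mathbb H^2\).
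In a hyperbolic cusp it is constant.
In a Seifert cusp \(\cH_0=u\,dz^2+u^{-1}\vartheta^2\) runs along a geodesic, with unit speed in \(\log u\), to the ideal point determined by the fibre.
Every geodesic with that endpoint comes from some choice of \(\vartheta\) in the cusp.

The two sides of a torus thus give two points of \(\overline{\mathbb H^2}\), which are distinct if they are ideal.
Fix a geodesic through them, choose \(\vartheta\) in the cusps accordingly, and extend \(\vartheta\) by a partition of unity.
In suitable linear coordinates on the torus, the flat metrics of the given area are
\[
\cH(\Phi)=\begin{pmatrix}e^P\cosh q&\sinh q\\ \sinh q&e^{-P}\cosh q\end{pmatrix},\qquad \Phi=(P,q),\qquad |d\Phi|^2=\cosh^2q\,dP^2+dq^2,
\]
and the chosen geodesic is \(q=0\).
The left cusp has \(P=s_L\log u^{2\nu}+c_L\) and the right cusp has \(P=-s_R\log u^{2\nu}+c_R\).
Here \(s_L\) and \(s_R\) equal \(0\) for hyperbolic cusps and \(1\) for Seifert cusps.
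We mostly discuss the left end; the right end is symmetric.

Finite symmetries cause no difficulty.
A Seifert piece has a finite regular cover which is a principal circle bundle over an oriented surface.
The operators of Section \ref{linear} commute with the deck group, so we argue as if \(B\) were such a surface.
The involution of a Klein bottle reflects \(\mathbb H^2\).
We take the geodesic perpendicular to the axis and use only symmetric data, so that the necks below are symmetric.

\subsection*{Notation}
On a piece, tensors are measured in \(g_0\)-orthonormal frames and differentiated by \(\partial_\tau\) and \(\nabla^{B}\).
Until Proposition \ref{exact}, all tensors on a Seifert piece are invariant along the fibres.
We put \(E(g)=T^2\operatorname{Ein}(g)\).
We write \(f\in\cS^\lambda\) if every derivative of \(f\) is bounded by \(C_NT^{-\lambda}e^{-Nr}\) for every \(N\).
We write \(f=\cO(T^{-\lambda})\) if every derivative is bounded by \(CT^{-\lambda}e^{Cr}\) on \(\{r\le\tau/10\}\).
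For functions of \(\log u\), \(\log v\), or the variables \(\xi,\eta\) below, \(f=O(\omega)\) means that every derivative is bounded by a constant times \(\omega\).
The letter \(\epsilon\) denotes an arbitrarily small positive number, which may change from line to line.

\subsection*{The model necks}
Let \(U=e^\xi\), \(V=e^\eta\), \(R=U+V\), \(x=U/R\), \(y=V/R\) and \(m=\min(\xi,\eta)\).
The Gowdy metric
\begin{equation}\label{gowdy}
-R^{-1/2}e^\kappa\,dU\,dV+R\,\cH(\Phi)
\end{equation}
is Ricci flat if
\begin{equation}\label{wm}
D_\xi\Phi_\eta+\tfrac12(x\Phi_\eta+y\Phi_\xi)=0,\qquad \kappa_\xi=\frac{|\Phi_\xi|^2}{2x},\qquad\kappa_\eta=\frac{|\Phi_\eta|^2}{2y}.
\end{equation}
The first equation makes the other two compatible, with \(\kappa_{\xi\eta}=-\frac12\Phi_\xi\cdot\Phi_\eta\).
For \(s=s_L+s_R\) and a constant \(w\), define
\begin{gather*}
\Theta=s_L-\frac{2s}\pi\arctan\sqrt{V/U},\qquad \Lambda=\frac1\pi\Big(s\log\frac{UV}R+w\Big),\qquad \Lambda_\infty=\frac{s\eta+w}\pi,\\
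\Gamma_-=\sqrt y\,\Lambda+\sqrt x\,\Theta,\qquad \Gamma_+=\sqrt x\,\Lambda-\sqrt y\,\Theta .
\end{gather*}

\begin{lem}\label{model}
For a suitable \(w\) there is a solution \(\Phi=(P_*,0)\), \(\kappa=\kappa_*\) of \eqref{wm} with
\(\partial_\xi P_*=\sqrt x\,\Gamma_-\) and \(\partial_\eta P_*=-\sqrt y\,\Gamma_+\), such that for \(\xi\ge\eta\ge1\)
\[
P_*=s_L\xi+c_L+U^{-1/2}G_*(\eta)+O(\eta V/U),\qquad G_*=-2e^{\eta/2}(\Lambda_\infty-2s/\pi),
\]
and symmetrically at the right end.
\end{lem}

\begin{proof}
We have \(\Theta_\xi=-\Theta_\eta=\frac s\pi\sqrt{xy}\), \(\Lambda_\xi=\frac s\pi y\) and \(\Lambda_\eta=\frac s\pi x\).
So both mixed derivatives of \(P_*\) equal \(-xy\Theta+\frac12\sqrt{xy}(x-y)\Lambda\), which is \(-\frac12(x\partial_\eta P_*+y\partial_\xi P_*)\).
For \(\xi\ge\eta\ge 1\),
\[
\partial_\xi P_*=s_L+\sqrt{V/U}(\Lambda_\infty-2s/\pi)+O(\eta V/U),
\]
and \(\partial_\eta P_*\to0\) as \(\xi\to\infty\).
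Integration gives the expansion with some constant in place of \(c_L\), and likewise on the right.
Since \(\int\sqrt{xy}\,d\xi=\pi\), raising \(w\) by one raises the difference of the two constants by one.
So \(w\) and an additive constant in \(P_*\) can be chosen to give \(c_L\) and \(c_R\).
\end{proof}

If \(s=0\), we orient the geodesic so that \(w\ge0\).
Then \(w\) is the distance between the two cusp shapes, and this is the double cusp of \cite{Re}.
We call the neck \emph{trivial} if \(s=w=0\), and then take \(\kappa_*=0\).
Put
\[
L(\eta)=\int_0^\eta\big(1+\tfrac12\Lambda_\infty^2\big),\qquad \alpha=\lim_{\eta\to\infty}\frac{\eta}{2L(\eta)}.
\]
Thus \(\alpha=0\) if \(s>0\), and \(\alpha=(2+w^2/\pi^2)^{-1}\) if \(s=0\).
At either end \(\alpha\le\nu/2\), with equality only for a trivial neck.
We fix constants \(\beta\) and \(a\) with
\[
\tfrac14<\beta<\tfrac12,\qquad \beta>\alpha\ \text{ for all nontrivial necks},\qquad \beta/2<a<\tfrac14 .
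\]

For \(\Phi=(P_*,0)+R^{-1/2}\psi\), the first equation in \eqref{wm} becomes
\begin{equation}\label{psi}
\psi_{\xi\eta}+\cV\psi=\mathcal F(\psi),\qquad \cV=\operatorname{diag}\big(\tfrac14xy,\ \tfrac14xy+\sqrt{xy}\,\Gamma_-\Gamma_+\big).
\end{equation}
Here \(R^{-1/2}\mathcal F\) is a smooth function of \(R^{-1/2}(\psi,\partial\psi)\) which vanishes to second order at zero and has coefficients \(O(m^2)\).
We work on quadrants \(\{\xi,\eta\ge\xi_0\}\), with \(\xi_0\ge1\) so large that \(\Lambda\ge2\) if \(s>0\).
Note that \(\Gamma_-\ge\sqrt y(\Lambda-s/2)\) and \(\Gamma_+\ge\sqrt x(\Lambda-s/2)\); for \(s=1\) it is simpler to use the weaker bounds with \(\Lambda-1\), and we only need
\begin{equation}\label{gam}
\Gamma_-\ge\tfrac12\sqrt y\,\Lambda,\qquad \Gamma_+\ge\tfrac12\sqrt x\,\Lambda .
\end{equation}
The operator \(\partial_+=\partial_\xi+\partial_\eta\) annihilates \(x,y,\Theta\), and \(\partial_+\Lambda=s/\pi\).
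Therefore
\begin{equation}\label{pot}
\cV\ge0,\qquad \cV=O(m^2e^{-|\xi-\eta|/2}),\qquad 0\le\partial_+\cV\le C\cV/m .
\end{equation}

\section{Necks and Their Bounds}\label{necks}

When \(s>0\) the potential \(\cV\) is unbounded.
The signs in \eqref{pot} nevertheless give estimates with only polynomial loss.

\begin{lem}\label{lin}
Consider \(\psi_{\xi\eta}+\cV\psi=f\) on a quadrant.
\begin{enumerate}
\item If \(\psi\) vanishes on the boundary, then \(|\psi|+|\partial\psi|\le C(\xi+\eta)^C\sup|f|\), with the supremum taken over the past of the point.
\item Suppose that \(\omega e^{\delta(\xi+\eta)}\) is nonincreasing in both variables for some \(\delta>0\), and that the derivatives of \(f\) up to order \(k\) are bounded by \(\omega\) on a future set.
Then there is a solution on that set whose derivatives up to order \(k+1\) are bounded by \(C(\xi+\eta)^C\omega\).
It is the only solution which decays exponentially in \(C^1\).
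\end{enumerate}
\end{lem}

\begin{proof}
Each component satisfies
\[
\partial_\eta(\psi_\xi^2+\cV\psi^2)+\partial_\xi(\psi_\eta^2+\cV\psi^2)=(\partial_+\cV)\psi^2+2f\partial_+\psi .
\]
For (1), multiply by \((\xi\eta)^{-C}\) and integrate over the past of the point.
For large \(C\), the derivatives of the weight absorb the right side up to \((\xi+\eta)f^2\).
This bounds \(\int\psi_\xi^2\,d\xi\) along each characteristic, and hence \(\psi\).

For (2), first let \(f\) have compact support and take the advanced solution.
Let \(I\) be the flux through the boundary of the future of a point, and \(I^*\) the supremum of \(I\) over that future.
Since \(\partial_+\cV\ge0\),
\[
I\le2\iint|f|(|\psi_\xi|+|\psi_\eta|)\le C\omega\sqrt{I^*}.
\]
So \(\sqrt{I^*}\le C\omega\).
Summing \(\int|\psi_\xi|\) over unit intervals gives \(|\psi|\le C\omega\).
A limit handles general \(f\), and the same identity gives uniqueness.
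In both parts, derivatives are bounded by differentiating the equation and integrating along characteristics.
\end{proof}

\begin{lem}\label{forward}
Let \(0<a_1<a\) and \(b\ge0\).
Suppose that \(F_L\) and \(F_R\) vanish for \(\xi\le\xi_1\) and satisfy \(|F^{(j)}|+|F^{(j+1)}|\le C_je^{(a_1+jb)\xi}\) for all \(j\ge0\).
If \(\xi_1\) is large, depending only on \(a_1\) and \(C_0\), then \eqref{psi} has a unique smooth solution on the quadrant with \(\psi(\xi,\xi_0)=F_L(\xi)\) and \(\psi(\xi_0,\eta)=F_R(\eta)\).
It satisfies \(|\psi|\le CR^{a_1+\epsilon}\) and
\begin{equation}\label{rho}
|\partial_\eta^{j+1}\psi|\le C_j'e^{(a_1+jb+\epsilon)\eta},\qquad |\partial_\eta^j\psi_{\xi\eta}|\le C_j'\rho\, e^{jb\eta},\qquad \rho=R^\epsilon\big(R^{a_1-1/2}e^{m/2}+R^{2a_1-1/2}\big),
\end{equation}
and the same with \(\xi\) and \(\eta\) exchanged.
The constants do not depend on \(\xi_1\).
\end{lem}

\begin{proof}
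Apply Lemma \ref{lin}(1) to \(\psi-F_L-F_R\), using the norm \(\|\psi\|=\sup R^{-a}(|\psi|+|\partial\psi|)\).
The linear solution has small norm when \(\xi_1\) is large.
Since \(a<1/4\), on the unit ball we have \(|\mathcal F|\le C\|\psi\|^2\) and the corresponding Lipschitz bound.
So there is a solution by contraction, and it depends continuously on \(F\).
As \(\mathcal F\) is bounded, a second application of Lemma \ref{lin} gives \(|\psi|+|\partial\psi|\le CR^{a_1+\epsilon}\).

The equation now gives \(|\psi_{\xi\eta}|\le C\rho\).
Since \(\int\rho\,d\xi\le Ce^{(a_1+\epsilon)\eta}\), this proves \eqref{rho} for \(j=0\).
Assume \eqref{rho} below order \(j\).
For \(i\le j\), the derivative \(\partial_\eta^i\) of each of \(\psi,\psi_\xi,\psi_\eta\) is then at most \(CR^{a_1+\epsilon}e^{ib\eta}\), except possibly for \(\partial_\eta^{j+1}\psi\).
Hence
\[
|\partial_\xi\partial_\eta^{j+1}\psi|\le CR^{a_1-1/2+\epsilon}|\partial_\eta^{j+1}\psi|+C\rho\,e^{jb\eta},
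\]
and Gr\"onwall's inequality in \(\xi\) completes the induction.
\end{proof}

Any solution on a quadrant with \(\psi=O(R^a)\) also satisfies \eqref{rho}, with \(a_1=a\) and \(b=0\).
For solutions of either kind we define the \emph{outgoing} and \emph{incoming fields} at the left end,
\[
F(\xi)=\psi(\xi,\xi_0),\qquad G(\eta)=(G_*(\eta),0)+\lim_{\xi\to\infty}\big(\psi(\xi,\eta)-F(\xi)\big).
\]
By \eqref{wm} and \eqref{rho},
\begin{equation}\label{kap}
|\kappa_\xi-\tfrac12\Gamma_-^2|\le Ce^{-\xi/4},\qquad |\kappa_\eta-\tfrac12\Gamma_+^2|\le Ce^{-\eta/4},
\end{equation}
and when \(\psi=O(R^a)\) these bounds hold with all derivatives.
We normalize \(\kappa\) so that \(\kappa-\kappa_*\to0\) as \(m\to\infty\).
The limit \(\kappa_L(\eta)=\lim_{\xi\to\infty}(\kappa-s_L\xi/2)\) exists, and \(\kappa_L'=\frac12e^{-\eta}|G'|^2\).
We identify the left end with the cusp by
\begin{equation}\label{chart}
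u^{2\nu}=U,\qquad dv=2\nu e^{\kappa_L}\,dV,\qquad\text{so that}\qquad V_{vv}=-\tfrac12|G_v|^2 .
\end{equation}
Put \(\ell(\eta)=\log v\).
Since \(\kappa_L'-\frac12\Lambda_\infty^2\) is exponentially small, l'H\^opital's rule gives
\begin{equation}\label{ell}
\ell'/L'\to1,\qquad V=v^{2\alpha+o(1)};\qquad\text{moreover}\qquad \ell''=\ell'(1+\kappa_L'-\ell').
\end{equation}

\begin{defn}
An \emph{admissible neck} \(\cN\) is a solution on some quadrant with \(\psi=O(R^a)\), together with a primitive \(v\) as in \eqref{chart} at each end.
Its metric \eqref{gowdy} is denoted \(g_\cN\).
Its \emph{collars} are the regions \(0\le r\le\tau/10\) at the two ends.
\end{defn}

In the left collar \(v\le u^{11/9}\), so \(\eta\le\frac23\xi\) at late times.
In particular the collars are disjoint.
Put \(\zeta=\Phi-(s_L\xi+c_L,0)\) and \(\varkappa=\kappa-s_L\xi/2-\kappa_L-s_L\zeta^1\).
Then
\begin{equation}\label{collar}
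g_\cN=-(1+V/U)^{-1/2}e^{s_L\zeta^1+\varkappa}\,du\,dv+U(1+V/U)\,\cH(\Phi).
\end{equation}
In a \(g_0\)-orthonormal frame this is a smooth function of \((\zeta,\varkappa,V/U)\), equal to \(g_0\) at the origin.
Let \(W[\zeta]\) be its linear term in \(\zeta\).
For a trivial neck, let \(Y\) be its linear term in \(V/U\), evaluated at \(V/U=v/(2u^2)\).
Then \(Y\) solves the linearized vacuum equations, since \(\zeta=\varkappa=0\), \(V=cv\) is an exact solution for every \(c\).
For other necks put \(Y=0\).

\begin{lem}\label{expand}
There is \(\delta_0\in(0,1/16)\), the same for all admissible necks, such that in each collar
\[
g_\cN-g_0=W[u^{-\nu}(F+G)]+Y+\cO(T^{-\nu-\delta_0}),\qquad g_\cN-g_0=\cO(T^{-\nu/2-\delta_0}).
\]
Moreover all derivatives of \(g_\cN-g_0\) decay like a negative power of \(T\), uniformly in the collar.
\end{lem}

\begin{proof}
Lemma \ref{model} and two integrations of \eqref{rho} give
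\[
\zeta-u^{-\nu}(F+G)=O\big(\eta V/U\big)+O\big(U^{a-1+\epsilon}V^{1/2}+U^{2a-1+\epsilon}\big),
\]
where the first error is absent for a trivial neck.
By \eqref{wm}, \(\varkappa\) is the integral from \(\xi=\infty\) of a smooth function of \((V/U,\zeta,\zeta_\xi)\) bounded by \(C(s_LV/U+|\zeta|^2+|\zeta_\xi|^2)\).
By \eqref{ell}, changing from \(\eta\) to \(\log v\) costs only powers \(v^\epsilon\).
We have \(F=O(u^{2\nu a})\) and \(G=O(v^{\alpha+\epsilon})\), and for a trivial neck \(G=O(v^{a+\epsilon})\).

Recall that \(a<1/4\), and that \(\alpha<\nu/2\) for a nontrivial neck.
So for some \(\delta_0\) we get \(\zeta=\cO(T^{-\nu/2-\delta_0})\) and
\begin{equation}\label{rem}
\zeta-u^{-\nu}(F+G)=\cO(T^{-\nu-\delta_0}),\qquad \varkappa=\cO(T^{-\nu-\delta_0}).
\end{equation}
Also \(V/U=\cO(T^{-\nu-\delta_0})\) for a nontrivial neck.
For a trivial neck \(\kappa_L=O(V^{2a-1+\epsilon})\), so \(V=v/2+O(v^{2a+\epsilon})\).
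Taylor's formula in \eqref{collar} gives the first two claims.
The last follows from \(V/U\le U^{-1/3}\).
\end{proof}

The next lemma lets us change the incoming fields by any decaying amount.

\begin{lem}\label{backward}
Let \(\cN\) be admissible, let \(\mu>0\), and let \(\dot G=O(v^{-\mu})\) be given at each end.
There is an admissible neck \(\cN+\dot G\) such that in both collars
\[
g_{\cN+\dot G}-g_\cN=W[u^{-\nu}\dot G]+\cO(T^{-\nu-\mu-\delta}),\qquad \delta=\min(\mu/4,\delta_0/2).
\]
For changes with \(\mu>1\) we have \((\cN+\dot G_1)+\dot G_2=\cN+(\dot G_1+\dot G_2)\) at late times.
\end{lem}

\begin{proof}
We first find the new coordinates.
Regard \(G\) and \(V\) as functions of \(v\), put \(\tilde G=G+\dot G\), and solve \(\tilde V_{vv}=-\frac12|\tilde G_v|^2\).
The difference \((\tilde V-V)_{vv}\) is \(O(v^{\alpha-\mu-2+\epsilon})\).
Integrate it once from infinity.
Integrate again from infinity if \(\mu>\alpha\), and from a finite point otherwise.
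With \(\tilde\eta=\log\tilde V\), this gives
\begin{equation}\label{shift}
\tilde V-V=O(v^{\alpha-\mu+\epsilon}),\qquad\tilde\eta-\eta=O(v^{-\alpha-\mu+\epsilon}).
\end{equation}
Express \(\tilde G\) as a function of \(\tilde\eta\) and \(G\) as a function of \(\eta\), and let \(G^\sharp\) be the difference of these two functions.
By \eqref{shift} and \eqref{ell}, \(G^\sharp=O(e^{-(\mu-\epsilon)L})\).

We next solve \eqref{psi} in the form \(\tilde\psi=\psi+G_L^\sharp(\eta)+G_R^\sharp(\xi)+\psi_1\).
The weight
\[
\omega=\exp\big(-(\mu-\epsilon)L(m)-\delta'|\xi-\eta|\big),\qquad\delta'=\min(\mu/2,1/8),
\]
is allowed in Lemma \ref{lin}(2), because \(L'\ge1\).
The derivative of \(\mathcal F\) near \(\psi\) has coefficients \(O(R^{-1/4})\).
Together with \eqref{pot}, this shows that the source for \(\psi_1\) is \(O(\omega)\) plus a term with Lipschitz constant \(O(R^{-1/4})\).
A contraction on a late quadrant gives \(\psi_1\), bounded in \(C^1\) by \(C(\xi+\eta)^C\omega\).
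It is unique among exponentially decaying solutions.
The same contraction works in \(C^k\) on future sets \(\{R\ge R_k\}\), and regularity propagates through the remaining compact set.
So all derivatives obey such bounds, and \(\tilde\psi=O(R^a)\).

The incoming field of \(\tilde\psi\) is \(\tilde G\), up to a constant.
The equation for \(\tilde V\) therefore shows that \(2\nu e^{\tilde\kappa_L}\tilde V_v\) is constant.
It tends to \(1\) by \eqref{shift} and the normalization of \(\kappa\).
Hence \(\tilde V(v)\) is a choice of coordinates \eqref{chart} for the new neck.

It remains to compare the two metrics in a collar, where \(V/U=\cO(T^{-1+\epsilon})\).
At fixed \((\xi,\eta)\), the change in \(\zeta\) is \(u^{-\nu}G_L^\sharp+\cO(T^{-\nu-\mu-\delta'+\epsilon})\).
The change in \(\varkappa\) is \(\cO(T^{-3\nu/2-\mu+\epsilon})\), by its integral formula.
Passing to fixed \((u,v)\) shifts \(\eta\) as in \eqref{shift}.
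This turns \(G_L^\sharp\) into \(\dot G\), changes the remainders \eqref{rem} by \(\cO(T^{-\nu-\mu-\delta_0+\epsilon})\), and changes \(V/U\) by \(\cO(T^{\alpha-2\nu-\mu+\epsilon})\).
The estimate now follows from \eqref{collar}.

If \(\mu>1\), then \(\tilde V\) is determined by \(\tilde V-V\to0\), and \(\tilde\psi\) by the uniqueness above.
This gives the last claim.
\end{proof}

\section{Linearization}\label{linear}

Fix a piece.
Let \(\cE\) be the linearization of \(E\) at \(g_0\), computed in the Seifert case as if \(d\vartheta=0\).
The form \(d\vartheta\) has compact support and scale invariant size \(T^{-1}\).
So \(E(g_0)\in\cS^1\), and the true linearization differs from \(\cE\) by an operator with coefficients in \(\cS^1\).
On a hyperbolic piece \(E(g_0)=0\).
Let \(\cS\) denote the time independent tensors on \(B\) whose derivatives all decay faster than every \(e^{-Nr}\).

\begin{lem}\label{div}
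If all derivatives of a tensor lie in \(L^2(B)\), then in each cusp it differs from its average over the translations in \(z\) by an element of \(\cS\).
The divergence, from trace-free symmetric tensors in \(\cS\) to one-forms in \(\cS\), has a continuous right inverse.
For \(n=2\), so does the divergence from one-forms in \(\cS\) to functions in \(\cS\) with integral zero.
\end{lem}

\begin{proof}
The cross sections have diameter at most \(Ce^{-r}\).
So the Poincar\'e inequality gives \(\|e^{Nr}f\|_{L^2}\le C\|f\|_{H^N}\) when \(f\) has average zero.
Sobolev embedding costs only a fixed power of \(e^r\).

Let \(K\) be the conformal Killing operator.
Since \(\Ric<0\), the elliptic operator \(K^*K\) is coercive.
So \(\dv h=Z\) has a solution \(h=K\mathsf v\) with all derivatives in \(L^2\).
The average of \(h\) has no trace-free part along the cross section.
Its other orthonormal components are determined by
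\begin{equation}\label{ode}
(\partial_r-n)h_{rr}=Z_r,\qquad(\partial_r-n)h_{rz}=Z_z .
\end{equation}
Since \(e^{nr}\notin L^2\), these components are given by integration from infinity, and lie in \(\cS\).
For one-forms use \(df\), where \(\Delta f\) is the given function; zero is an isolated eigenvalue of \(\Delta\).
The corresponding equation in the cusp has homogeneous solution \(e^r\notin L^2\).
\end{proof}

For \(n=3\), let \(\mathcal P\) be the space of transverse traceless tensors in \(L^2(B)\).
An element \(\phi\) gives the perturbation \(T^2\phi\) of \(g_0\).
For \(n=2\), write the metric as \(e^{-2\gamma}\bar g+e^{2\gamma}(\vartheta+T\mathsf a)^2\).
Then \(\cE\) decouples into the linearized Einstein operator for \(\bar g\), the Maxwell operator for \(T\mathsf a\), and the wave operator for \(\gamma\) \cite{CM}.
Let \(\mathcal P\) consist of triples in \(L^2(B)\): a transverse traceless perturbation of \(\bar g\), a coclosed one-form \(\mathsf a\), and a function \(\gamma\).
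In both cases, on \(\mathcal P\)-valued fields \(\cE\) is, up to a constant invertible map of the components,
\begin{equation}\label{wave}
\partial_\tau^2+2\nu\partial_\tau+\cL .
\end{equation}

For \(n=3\), \(\cL=\nabla^*\nabla-2\).
Koiso's identity \(\|\nabla\phi\|^2=3\|\phi\|^2+\frac12\|d^\nabla\phi\|^2\) gives \(\cL\ge1=\nu^2\) (cf.\ \cite{AM}).
For \(n=2\), \(\cL\) vanishes on the first component, which is finite dimensional, and is the Hodge Laplacian on the other two.
Its spectrum below \(\nu^2=1/4\) consists of finitely many eigenvalues \(\nu^2-\beta_i^2\) of finite multiplicity, with \(\beta_i>0\) \cite{LP}.
Fix \(\beta_0\in(0,1/4)\) smaller than every \(\beta_i\).

By \eqref{ode} and its analogue for one-forms, the average of an element of \(\mathcal P\) in a cusp has only two nonzero components.
They form a vector \(\zeta\in\mathbb R^2\) whose metric perturbation is \(W[\zeta]\).
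For \(n=2\) we have \(\gamma=-\zeta^1/2\) and \(\mathsf a=\zeta^2e^{-r}dz\).
On \(\zeta\) the operator \(\cL\) is \(-\partial_r^2+2\nu\partial_r\), so \eqref{wave} becomes \(\partial_\tau^2-\partial_r^2\) acting on \(u^\nu\zeta\).
In particular \(\cE W[u^{-\nu}(F(\log u)+G(\log v))]=0\).

Let \(\chi\) be a smooth function which is \(0\) on \((-\infty,0]\) and \(1\) on \([1,\infty)\).
Expressions such as \(\chi W\) mean \(\chi(r)W\), summed over the cusps.
For a function on \([0,\infty)\), put \(\|G\|_{k,\beta'}=\sup_\ell e^{-\beta'\ell}\sum_{j\le k}|G^{(j)}(\ell)|\).

\begin{prop}\label{solve}
\begin{enumerate}
\item Let \(\lambda'>\lambda>\nu\), and let \(E\in\cS^\lambda\) have spacetime divergence in \(\cS^{\lambda'}\).
There are \(h\in\cS^{\lambda-\epsilon}\) and \(G=O(v^{\nu-\lambda+\epsilon})\) with \(\cE(h+\chi W[u^{-\nu}G])-E\in\cS^{\lambda'}\).
\item There are an integer \(k_0\) and an affine map \(\cR\), from functions of \(\log v\) to functions of \(\log u\) (one for each cusp), with the following properties.
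Let \(\beta'>0\), with \(\beta'<\beta_0\) if \(n=2\).
Then \(\|\cR G\|_{k,\beta'}\le C(1+\|G\|_{k+k_0,\beta'})\) for all \(k\).
If \(G=O(v^{\beta'})\) and \(\beta'<\nu\), there is \(h\in\cS^{\nu-\beta'}\) with
\[
\cE\big(h+\chi W[u^{-\nu}(G+\cR G)]+\chi Y\big)\in\cS^{\nu+\beta_0}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The constraints.}
Let \(E\in\cS^\lambda\) have divergence in \(\cS^{\lambda'}\), where \(\lambda'>\lambda>0\) and \(\lambda\ne1\).
For a spatial perturbation \(T^2h\) of the cone, put \(Z=\dv h-d\tr h\).
The normal components of \(\cE h=E\) are
\[
\partial_\tau Z=2E_{0\,\cdot},\qquad (n-1)(\partial_\tau+1)\tr h=2E_{00}-\dv Z .
\]
These ordinary differential equations determine \(Z\) and \(\tr h\) in \(\cS^\lambda\).
Lemma \ref{div} then gives the trace-free part of \(h\).
The remaining source is spatial, so its trace and divergence lie in \(\cS^{\lambda'}\).
By Lemma \ref{div} it is transverse traceless modulo \(\cS^{\lambda'}\).

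For \(n=2\) there is also a Maxwell source \(J\), and the constraint is \((\partial_\tau+1)\dv\mathsf a=J_0\) up to a constant factor.
The charge \(\int_BJ_0\) tends to zero and its derivative is \(O(e^{-\lambda'\tau})\), so it vanishes modulo \(\cS^{\lambda'}\).
Lemma \ref{div} then solves the constraint and makes the remaining source coclosed modulo \(\cS^{\lambda'}\).
We are left with \eqref{wave} and a \(\mathcal P\)-valued source \(f\in\cS^\lambda\).

\emph{The wave equation.}
The field \(e^{\nu\tau}\phi\) satisfies an equation with operator \(\partial_\tau^2+\cL-\nu^2\).
On the part of the spectrum with \(\cL\ge\nu^2\), its propagator grows at most linearly in every Sobolev norm.
There we use Duhamel's formula, from infinity if \(\lambda>\nu\) and from the initial time if \(\lambda<\nu\).
On the remaining eigenspaces the operator is \((\partial_\tau-\beta_i)(\partial_\tau+\beta_i)\).
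We invert each factor from infinity when the integral converges, and from the initial time otherwise.
Except for finitely many \(\lambda\), we obtain \(\phi\) with all derivatives \(O(e^{-\lambda\tau})\) in \(L^2\).

Let \(\zeta\) and \(f_0\) be the averages of \(\phi\) and \(f\) in a cusp.
Extend \(f_0\) smoothly to the past so that it vanishes at early times, and set
\[
\varphi(\tau,r)=-\frac12\int_r^\infty\!\!\int_{|\tau'-\tau|\le r'-r}u^\nu f_0\,d\tau'dr'\ \in\cS^{\lambda-\nu}.
\]
Then \(u^\nu\zeta-\varphi\) solves the free wave equation, so it equals \(F_1(\tau-r)+G_1(\tau+r)\).
All of its derivatives are \(O(e^{(\nu-\lambda)\tau})\) in \(L^2(dr)\), and hence uniformly in \(r\).

\emph{Proof of (1).}
Lower \(\lambda\) slightly to avoid the exceptional values.
Letting \(\tau\to\infty\) with \(\tau-r\) fixed shows that \(F_1\) is constant, so we may take \(F_1=0\).
Then \(G=G_1\) has the stated decay, and \(\phi-\chi u^{-\nu}G\in\cS^\lambda\) by Lemma \ref{div}.

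\emph{Proof of (2).}
Take \(\lambda=\nu-\beta'\) and the source \(-\cE(\chi W[u^{-\nu}G]+\chi Y)\), which is divergence free and supported in \(0\le r\le1\).
The part coming from \(G\) is already \(\mathcal P\)-valued.
The part coming from \(Y\) is fixed, occurs only for \(n=3\), and lies in \(\cS^{1-\epsilon}\) after the constraints are solved.
The rule for choosing \(\phi\) does not depend on \(\beta'\) in the stated range.

The initial data of \(\phi\) are combinations of the low eigenfunctions, whose averages are multiples of \(e^{(\nu-\beta_i)r}\).
So we can normalize \(G_1\) to be \(O(v^{-\beta_0})\), and discarding it leaves an error in \(\cS^{\nu+\beta_0}\).
Define \(\cR G=F_1\).
Evaluating at \(r=1\) and using Sobolev embedding bounds \(\cR G\) with a fixed loss of derivatives.
For the part coming from \(G\), this estimate does not need \(\beta'<\nu\).
\end{proof}

\section{The Corrected Metric}\label{corrected}

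Decrease \(\delta_0\) so that \(\delta_0<\frac12-\beta\).

\begin{defn}
A \emph{configuration} consists of an admissible neck for each torus and a tensor \(h\in\cS^{\nu/2+\delta_0}\) on each piece.
Its metric is
\[
g=g_0+\chi(r)(g_\cN-g_0)+\chi(2-20r/\tau)\,h
\]
on \(\{r\le\tau/10\}\), and \(g=g_\cN\) between the two collars of each neck.
It has \emph{order} \(\mu\) if \(E(g)\in\cS^{\nu+\mu}\) on every piece.
\end{defn}

At late times \(g\) is a Lorentzian metric on \(M\times\mathbb R\), and it is Ricci flat between the collars.
The cutoff on \(h\) causes errors which lie in every \(\cS^\lambda\).
For \(r\ge1\) we have \(E(g_\cN)=0\), so every term of \(E(g)\) there contains a factor of \(h\).
Thus all errors decay rapidly in the cusps.

\begin{prop}\label{first}
There is a configuration of positive order.
\end{prop}

\begin{proof}
We look for necks whose fields satisfy \(F\approx\cR G\) on every piece.
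Fix \(a_0\in(\beta/2,a)\), and \(b>0\) so small that
\[
a_1:=a_0+b<a,\qquad\beta+(k_0+1)b<2a_0 .
\]
Suppose that at each cusp we are given \(F\), vanishing for \(\xi\le\xi_1-1\), with
\begin{equation}\label{Fb}
|F^{(j)}|\le C_je^{(a_0+jb')\xi}\qquad\text{for all }j,
\end{equation}
where \(0<b'\le b\).
Lemma \ref{forward} gives the necks.
Define \(v\) by \eqref{chart} with \(v(\xi_0)=1\).

The \(\eta\)-derivatives of \(G\) up to order \(k\) are bounded by \(Ce^{(1/2+kb'+\epsilon)\eta}\), and by \(Ce^{(a+kb')\eta}\) for a trivial neck.
By \eqref{kap}, \(v\) and \(\ell'\) are uniformly comparable to their values for the model neck.
By \eqref{ell}, \(|\ell^{(j+1)}|\le Ce^{(jb'+\epsilon)\eta}\).
As a function of \(\log v\), the incoming field therefore satisfies \(\|G\|_{k,\beta+kb'}\le C_k\) at hyperbolic cusps.
At Seifert cusps \(\alpha=0\), and so \(\|G\|_{k,\epsilon}\le C_k\).
We now apply Proposition \ref{solve}(2) and return to the variable \(\xi=2\nu\log u\).
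At every cusp,
\begin{equation}\label{gain}
|\partial_\xi^k\cR G|\le C_k\,e^{(\beta+(k+k_0)b')\xi/2},
\end{equation}
with constants independent of \(\xi_1\).
Thus one reflection loses \(k_0\) derivatives but halves \(b'\).

Choose \(\varsigma\in C_c^\infty(-1,1)\) with integral one and with vanishing moments of orders \(1,\dots,N\), where \(Nb>1\).
Put
\[
SZ(\xi)=\int Z(\xi-e^{-b\xi}t)\,\varsigma(t)\,dt .
\]
Let \(\mathcal K\) be the set of continuous \(Z\), one for each cusp, which vanish for \(\xi\le\xi_1\) and satisfy \(|Z|\le e^{a_0\xi}\).
Give it the norm \(\sup e^{-a_0\xi}|Z|\).
For \(Z\in\mathcal K\), the function \(F=SZ\) satisfies \eqref{Fb} with \(b'=b\) and uniform constants.

Consider the map \(Z\mapsto\chi(\xi-\xi_1)\cR G\).
By \eqref{gain}, its image is bounded in \(C^1\) with a weight strictly smaller than \(e^{a_0\xi}\).
So for large \(\xi_1\) the image is a relatively compact subset of \(\mathcal K\).
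The map is continuous.
Indeed \(\psi\), and hence \(G\) and \(v\), depend continuously on \(Z\) on compact sets, and interpolation with the uniform bounds above gives convergence in the required weighted norms.
Schauder's theorem gives a fixed point \(Z\).

The operator \(S\) preserves bounds of the form \eqref{Fb}.
So if \(F=SZ\) satisfies \eqref{Fb} for some \(b'\), then by \eqref{gain} it does so for \(b'/2\).
Hence \(Z\) and \(F\) are \(O(e^{(a_0+\epsilon)\xi})\), with all derivatives.
By Lemma \ref{forward} the necks are admissible.
By Taylor's formula, \(F-\cR G=SZ-Z=O(e^{-\xi/2})\) for large \(\xi\).

Now \(G=O(v^\beta)\) at hyperbolic cusps and \(G=O(v^\epsilon)\) at Seifert cusps.
Take \(h\) from Proposition \ref{solve}(2).
By Lemma \ref{expand}, the linear part of \(E(g)\) lies in \(\cS^{\nu+\mu}\) for some \(\mu>0\).
The quadratic terms lie in \(\cS^{\nu+2\delta_0}\).
The terms involving \(d\vartheta\) lie in \(\cS^1\), and they occur only when \(\nu=1/2\).
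\end{proof}

\begin{prop}\label{formal}
There is a configuration with \(E(g)\in\cS^\lambda\) for every \(\lambda\).
\end{prop}

\begin{proof}
Suppose a configuration has order \(\mu>0\).
By the Bianchi identity and Lemma \ref{expand}, the divergence of \(E(g)\) for the flat model lies in \(\cS^{3\nu/2+\mu}\).
Apply Proposition \ref{solve}(1) to \(-E(g)\), obtaining \(\dot h\in\cS^{\nu+\mu-\epsilon}\) and \(\dot G=O(v^{-\mu+\epsilon})\).
Replace \(h\) by \(h+\dot h\), and each neck \(\cN\) by \(\cN+\dot G\).
By Lemma \ref{backward}, this changes \(E(g)\) by \(\cE(\dot h+\chi W[u^{-\nu}\dot G])\), modulo \(\cS^{\nu+\mu+\delta-2\epsilon}\).
The new configuration therefore has order \(\mu+\min(\mu/5,\delta_0/3)\).

Starting from Proposition \ref{first}, we obtain configurations \((\cN_j,h_j)\) of orders \(\mu_j\to\infty\), with corrections \(\dot G_j,\dot h_j\).
Renumber so that \(\mu_1>2\).
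Form the Borel sums
\[
\dot G=\sum_j\chi(\log v-\tau_j)\dot G_j,\qquad\dot h=\sum_j\chi(\tau-\tau_j)\dot h_j,
\]
with \(\tau_j\to\infty\) sufficiently fast.
By the last claim of Lemma \ref{backward}, the configuration \((\cN_1+\dot G,h_1+\dot h)\) is obtained from \((\cN_j,h_j)\) by corrections \(O(v^{-\mu_j+\epsilon})\) and in \(\cS^{\nu+\mu_j-\epsilon}\).
So it has order \(\mu_j-\epsilon\) for every \(j\).
\end{proof}

\section{The Exact Solution}

Let \(g\) be the metric of Proposition \ref{formal}.
Mean curvature means the divergence of the future unit normal.

\begin{lem}\label{time}
The function \(\tau\) extends from the regions \(r\le\tau/20\) to a proper time function, with level sets diffeomorphic to \(M\), such that the following hold for large \(\tau\).
\begin{enumerate}
\item For \(\hat g=e^{-2\tau}g\) we have \(-\hat g(d\tau,d\tau)\asymp1\).
There are local frames in which the components of \(\hat g\), \(\hat g^{-1}\) and \(d\tau\), and the structure functions, are bounded with all their frame derivatives.
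\item \(\nabla^2\tau(p,p)\le-c\,d\tau(p)^2\) for all causal vectors \(p\), where \(c>0\).
\item The mean curvature of the level sets is positive and comparable to \(e^{-\tau}\).
\item The part of a level set outside the regions \(r\le r_1\) has \(\hat g\)-volume at most \(Ce^{-r_1}+o(1)\).
\end{enumerate}
\end{lem}

\begin{proof}
For \(r\le\tau/10\), the metric differs from a flat model by a negative power of \(T\).
Properties (1)--(3) hold for \(\log T\) in the model, where \(\nabla^2T\le0\), and they are stable under such perturbations.

On a neck write \(g_\cN=-e^{2A}d\xi\,d\eta+R\cH\), so that
\[
2A_\xi=1-x/2+\kappa_\xi,\qquad 2A_\eta=1-y/2+\kappa_\eta .
\]
By \eqref{gam} and \eqref{kap}, \(A_\xi\asymp1+y\Lambda^2\), and every derivative of \(A_\xi\) is at most \(CA_\xi\).
We compute
\[
\partial_\xi\Gamma_-=\sqrt y\,\big(\tfrac12\sqrt{xy}\,\Theta-\tfrac12x\Lambda+s/\pi\big)\le s\sqrt y .
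\]
Since \(\Lambda\to\infty\) when \(s>0\), it follows that \(A_{\xi\xi}\le o(1)A_\xi\) as \(m\to\infty\).
The same statements hold for \(\eta\).
Next, \(2A_{\xi\eta}=\frac12(xy-\Phi_\xi\cdot\Phi_\eta)\), so
\[
2|A_{\xi\eta}|\le\tfrac18+\tfrac12\sqrt{\kappa_\xi\kappa_\eta},\qquad 4A_\xi A_\eta\ge\tfrac12+\sqrt{2\kappa_\xi\kappa_\eta},\qquad\text{hence}\quad 2|A_{\xi\eta}|\le\sqrt2A_\xi A_\eta .
\]

Let \(p=p^\xi\partial_\xi+p^\eta\partial_\eta+p'\) be causal, with \(p'\) tangent to the torus.
Then \(|p'|^2\le e^{2A}p^\xi p^\eta\).
Since \(|\Phi_\xi|-x\le\kappa_\xi/2\le A_\xi\), we have
\[
\nabla^2A(p',p')=-e^{-2A}(A_\xi\partial_\eta+A_\eta\partial_\xi)|p'|^2\le2A_\xi A_\eta\,p^\xi p^\eta .
\]
With \(p_-=A_\xi p^\xi\) and \(p_+=A_\eta p^\eta\), this gives
\[
\nabla^2A(p,p)\le-(2-o(1))(p_-^2+p_+^2)+(2+\sqrt2)p_-p_+\le-c\,dA(p)^2 .
\]
The level sets of \(A\) have mean curvature
\[
e^{-A}\sqrt{A_\xi A_\eta}\,\Big(2+\frac x{A_\xi}+\frac y{A_\eta}+\frac{A_{\xi\eta}}{A_\xi A_\eta}-\frac{A_{\xi\xi}}{2A_\xi^2}-\frac{A_{\eta\eta}}{2A_\eta^2}\Big),
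\]
and the bracket is bounded and eventually at least \(1\).

For a small constant \(\sigma>0\), put
\[
n_-=1+\sigma y\Lambda^2,\qquad n_+=1+\sigma x\Lambda^2,\qquad \tau'=A-\tfrac12\log(n_-n_+).
\]
Any derivative of \(\log(n_-n_+)\) which involves \(\partial_\xi\) is at most \(C\sigma y\Lambda^2\le C\sigma A_\xi\), and similarly for \(\partial_\eta\).
So for small \(\sigma\), properties (2) and (3) pass from \(A\) to \(\tau'\).
Property (1) holds for \(\tau'\) in the frame
\[
n_-^{-1}\partial_\xi,\qquad n_+^{-1}\partial_\eta,\qquad e^{\tau'}R^{-1/2}e^{-P/2}\partial_1,\qquad e^{\tau'}R^{-1/2}e^{P/2}\partial_2,
\]
where \(\partial_1,\partial_2\) are the coordinate fields on the torus.

In the left collar, \(\tau'-\log T=\frac12\log(\ell'/(2\nu n_+))+o(1)\).
By \eqref{ell} this tends to a constant and has bounded frame derivatives.
By interpolation those derivatives tend to zero.
We join \(\log T\) to \(\tau'\) across \(\tau/20\le r\le\tau/10\) with a cutoff whose derivatives are at most \(C/\tau\).
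This preserves (1)--(3).

For (4), the region \(r_1\le r\le\tau/20\) contributes at most \(Ce^{-r_1}\).
Along the rest of a level set, \(\max(\xi,\eta)\) decreases toward the diagonal, so the tori have \(\hat g\)-area at most \(Ce^{-\tau/10}\).
The length of that part is polynomial in \(\tau\).
\end{proof}

From now on, norms and derivatives are those of \(\hat g\) and the normal to the level sets of \(\tau\).

\begin{prop}\label{exact}
For some \(\tau_1\) there is a smooth Ricci flat metric \(g'=e^{2\tau}(\hat g+\mathsf k)\) on \(\{\tau\ge\tau_1\}\), with \(|\hat\nabla^j\mathsf k|\le C_{j,N}e^{-N\tau}\) for all \(j\) and \(N\).
\end{prop}

\begin{proof}
Let \(\Upsilon\) be the \(g'\)-trace of the difference between the connections of \(g'\) and \(g\).
The reduced equation \(\Ric(g')=\frac12\mathrm{Lie}_\Upsilon g'\) has the form
\[
(\hat g+\mathsf k)^{\mu\lambda}\hat\nabla_\mu\hat\nabla_\lambda\mathsf k=2\Ric(g)+\mathcal G(\mathsf k,\hat\nabla\mathsf k),\qquad\mathcal G(0,0)=0 .
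\]
By Lemma \ref{time}(1), its coefficients are bounded with all derivatives.
The normal flow distorts the metrics of the level sets by at most \(e^{C\tau}\).
So their volumes are at most \(e^{C\tau}\), and \(\sup|f|\le e^{C\tau}\|f\|_{H^2}\).

Solve backward from \(\tau=\tau_*\) with zero data.
Let \(\mathsf E_j\) be the \(L^2\) norm, on a level set, of the derivatives of \(\mathsf k\) up to order \(j\).
While \(\mathsf k\) is small in \(C^3\), the standard energy estimate gives
\[
\mathsf E_5(\tau)\le C_Ne^{-N\tau}+C_N\int_\tau^{\tau_*}e^{C(\tau'-\tau)}e^{-N\tau'}d\tau'\le C_N'e^{-N\tau}
\]
for all large \(N\).
Here \(C\) does not depend on \(N\), and no constant depends on \(\tau_*\).
The Sobolev inequality then improves the smallness assumption on \([\tau_1,\tau_*]\), for a fixed large \(\tau_1\).
The same bounds follow for every \(\mathsf E_j\) by induction, since in each product all factors but one are already bounded pointwise.
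Letting \(\tau_*\to\infty\) along a subsequence gives a solution with the stated decay.

By the Bianchi identity, \(\Upsilon\) satisfies a homogeneous linear wave equation with bounded coefficients.
Its energy at time \(\tau\) is at most \(e^{C(\tau_*-\tau)}\) times its energy at time \(\tau_*\).
The latter decays faster than any exponential, so \(\Upsilon=0\).
\end{proof}

\section{Asymptotic Behavior}

\begin{thm}\label{main}
Let \(M\) be a closed, connected, orientable, aspherical three-manifold which is not geometric.
For each Seifert piece, prescribe a complete hyperbolic metric of finite area on the base and a length for the regular fibre.
There is a smooth Ricci flat Lorentzian metric on \(M\times[t_0,\infty)\) whose slices \((M_t,g_t)\) are Cauchy surfaces of constant mean curvature \(3/t\), with the following properties.
\begin{enumerate}
\item Every future inextendible causal geodesic is future complete.
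\item Relative to the unit normal, \(|\nabla^k\operatorname{Rm}|\le C_kt^{-2-k}\) for all \(k\).
\item There are embeddings \(\iota_t\) into \(M_t\) of compact sets exhausting the pieces, isotopic to the inclusions, such that smoothly on compact sets
\[
t^{-2}\iota_t^*g_t\to g_B\ \text{ on hyperbolic pieces},\qquad t^{-2}\iota_t^*g_t\to\tfrac49g_B\ \text{ on Seifert pieces}.
\]
The \(g_t\)-lengths of the regular fibres tend to the prescribed values.
\item The reduced volume \(t^{-3}\vol(M_t)\) tends to the total volume of the hyperbolic pieces.
\item On each neck the metric agrees with a \(T^2\)-symmetric vacuum metric up to errors smaller than every power of \(t\).
Let \(s\) be the number of Seifert sides of the neck, and let \(\mathcal A(t)\) be the least area of an orbit which meets \(M_t\).
Then
\[
\log\mathcal A(t)\sim\frac{4\log t}{3+w^2/\pi^2}\quad(s=0),\qquad\log\mathcal A(t)\sim\Big(\frac{12\pi^2}{s^2}\log t\Big)^{1/3}\quad(s=1,2).
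\]
\end{enumerate}
\end{thm}

\begin{proof}
Take the metric \(g'\) of Proposition \ref{exact}.
It also satisfies Lemma \ref{time}.
The level sets of \(\tau\) are compact and spacelike, so they are Cauchy surfaces, and \(\tau\to\infty\) along every future inextendible causal geodesic.
By Lemma \ref{time}(2), \(e^{c\tau}\) is a concave function of the affine parameter.
It therefore grows at most linearly, which proves (1).

By Lemma \ref{time}(3), there is \(C\) such that the level set \(\tau=\log t-C\) has mean curvature greater than \(3/t\), and the level set \(\tau=\log t+C\) has mean curvature less than \(3/t\).
Gerhardt's barrier theorem \cite{Ge} gives a smooth spacelike Cauchy surface \(M_t\) of mean curvature \(3/t\) between them.
In vacuum, a compact surface of given nonzero constant mean curvature is unique by the maximum principle.
The linearized operator \(-\Delta+|\mathrm{II}|^2\) is invertible and has a positive inverse.
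So the \(M_t\) form a smooth foliation of a future end.

We next use Bartnik's gradient estimate \cite[Theorem 3.1]{Ba}.
It bounds the tilt of a closed spacelike surface of constant mean curvature in terms of that constant, the oscillation of the time function on the surface, and bounds for the Ricci tensor, the lapse and the derivatives of the reference normal.
For \(t^{-2}g'\) and the time function \(\tau\), all of these are bounded uniformly in \(t\).
So the \(M_t\) are uniformly spacelike.
After unwrapping the short tori and circles, elliptic regularity bounds all derivatives of their height functions.
This gives (2).

Over a piece, write \(M_t\) as a graph \(\tau=\log t+f_t\), and let \(\iota_t\) be the graph map.
Along a subsequence, \(f_t\) converges smoothly on compact sets.
The limit \(f\) is bounded with all derivatives.
In the Seifert case it is constant on the fibres, because these shrink in the rescaled metric.
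The graph of \(f\) has mean curvature \(3\) in the cone \(-dT^2+T^2g_B\).
That mean curvature equals \(e^{-f}(n+\Delta f)\), up to terms bounded by \(C|\nabla f|\).
The Omori--Yau maximum principle on the complete base gives
\[
ne^{-\inf f}\le3\le ne^{-\sup f}.
\]
Hence \(f=\log(n/3)\), whatever the subsequence, and (3) follows.

Since the height and the tilt of \(M_t\) are bounded, Lemma \ref{time}(4) also holds on \(M_t\).
The Seifert pieces contribute no volume in the limit, so (3) gives (4).

The first claim of (5) follows from Proposition \ref{exact}.
The orbits meeting \(M_t\) have \(|\tau-\log t|\le C\).
Since \(\tau\) increases in both \(\xi\) and \(\eta\), and \(\log R=\max(\xi,\eta)+O(1)\), the least value of \(\log R\) is attained on the diagonal up to a bounded error.
There \(\tau\sim A\) and
\[
\frac{d}{d\xi}\,2A(\xi,\xi)=\tfrac32+\tfrac12(\Lambda^2+\Theta^2)+o(1).
\]
If \(s=0\), then \(\Lambda=w/\pi\) and \(\Theta=0\).
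If \(s>0\), then \(\Lambda\sim s\xi/\pi\).
Integrating gives the two formulas.
\end{proof}

\appendix
\section{Concordance of Notations}

The necks are \(T^2\)-symmetric solutions on \(\mathbb R\times T^2\) with vanishing twist, and they are not polarised in general.
The variables of \cite{BIL} correspond to those used here as follows.
\[
\begin{array}{c|ccccc}
\text{\cite{BIL}}&\tau&\theta&V&Q&\rho,\ K\\\hline
\text{this paper}&\log R&V-U&\log(Re^P\cosh q)&e^{-P}\tanh q&0
\end{array}
\]

\end{document}
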